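\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Out}{\mathrm{Out}(F_n)}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\bd}{\partial CV_n}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\UT}{\mathcal{UT}}
\newcommand{\OO}{\mathcal{O}}

\title[Rigidity of the boundary of Outer space]{Rigidity theorems for the action of $\Out$ on the boundary of Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F_n$ be a free group of rank $n\geq 3$, let $\bd$ be the boundary of its Outer space, and let $\UT$ be the non-Hausdorff quotient of $\bd$ obtained by forgetting the metrics of the trees. We prove that every homeomorphism of $\bd$ is isotopic to a unique element of $\Out$, and is equal to that element on the whole limit set. The inclusion of $\Out$ in $\Homeo(\bd)$ is a homotopy equivalence. We also prove that the homeomorphism group of $\UT$ is exactly $\Out$, and we give a local rigidity statement for homeomorphisms between open subsets of $\bd$.
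\end{abstract}

\maketitle

\section{Introduction}

Throughout, $F_n$ is a free group of rank $n\geq 3$, and a \emph{tree} is an $\mathbb R$-tree with an isometric action of $F_n$. Outer space $CV_n$ is the space of homothety classes of minimal simplicial trees with free action \cite{CV}. Translation lengths embed it in a projective space, in which its closure $\overline{CV}_n$ is compact \cite{CM}. The points of the closure are the \emph{very small} trees: the nontrivial minimal trees whose arc stabilizers are trivial or maximal cyclic and whose tripod stabilizers are trivial \cite{CL,BF2}. The boundary $\bd=\overline{CV}_n\setminus CV_n$ is a compact metrizable space of dimension $3n-5$ \cite{GL}, and $\Out$ acts on it by homeomorphisms. We give $\Homeo(\bd)$ the topology of uniform convergence.

A \emph{free splitting} is a nontrivial minimal simplicial tree with trivial edge stabilizers. A \emph{tip} of a free splitting is a vertex of its quotient graph of groups which has valence one and infinite cyclic group. Let $\OO$ be the set of free splittings in which every vertex with nontrivial group is a tip. Guirardel showed that $\OO$ is open in $\overline{CV}_n$ and that $\Out$ acts on it properly discontinuously \cite{Gu}. We set
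\[
\Lambda=\bd\setminus\OO,\qquad \Omega=\bd\cap\OO ,
\]
and we call $\Lambda$ the \emph{limit set}. It contains every non-simplicial very small tree.

The boundary of Outer space is the counterpart of Thurston's boundary of Teichm\"uller space. The latter is a sphere, so its topology remembers nothing of the mapping class group. We show that the topology of $\bd$, with no further structure, determines $\Out$ and its action on the limit set.

\begin{theorem}\label{th1}
Let $n\geq 3$.
\begin{enumerate}
\item For every homeomorphism $h$ of $\bd$ there is a unique $\Phi\in\Out$ such that $h=\Phi$ on $\Lambda$.
\item The group $K$ of homeomorphisms which fix $\Lambda$ pointwise is open in $\Homeo(\bd)$ and contractible.
\end{enumerate}
Thus $\Homeo(\bd)=K\rtimes\Out$, every homeomorphism of $\bd$ is isotopic to a unique element of $\Out$, and the inclusion $\Out\to\Homeo(\bd)$ is a homotopy equivalence.
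\end{theorem}

We shall see that every point of $\Omega$ is moved by some element of $K$, so $\Lambda$ cannot be replaced by a larger set.

Two very small trees are \emph{equivalent} if there is an equivariant bijection between them which sends each segment homeomorphically onto a segment. The quotient space $\UT$ of $\bd$ by this relation is the space of \emph{unmeasured trees}. It is not Hausdorff.

\begin{theorem}\label{th2}
For $n\geq 3$, the natural homomorphism $\Out\to\Homeo(\UT)$ is an isomorphism.
\end{theorem}

Both theorems fail for $n=2$, where the action is not faithful.

There is also a local statement. We call an arational tree (see \cite{BR}) \emph{uniquely ergodic} if no other point of $\bd$ has the same dual lamination. Attracting trees of fully irreducible automorphisms are examples. Such trees are dense in $\Lambda$, by Proposition \ref{density} below.

\begin{theorem}\label{th3}
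Let $n\geq3$ and let $h:U\to V$ be a homeomorphism between open subsets of $\bd$. Every uniquely ergodic arational tree in $U$ has a neighborhood in $\Lambda$ on which $h$ agrees with an element of $\Out$.
\end{theorem}

Several rigidity theorems for $\Out$ are known. This group is the automorphism group of the spine of Outer space \cite{BV}, of the free splitting graph \cite{AS}, of graphs of cyclic splittings \cite{HW} and of the free factor complex \cite{BB}. It is also the isometry group of the Lipschitz metric \cite{FM}. In each case the maps are assumed to preserve a simplicial or metric structure. To my knowledge, the corresponding problem for homeomorphisms of the boundary, measured or unmeasured, was open in every rank $n\geq3$. For surfaces, Papadopoulos proved that a homeomorphism of the space of unmeasured foliations agrees with a mapping class on a dense subset \cite{Pa}, and Ohshika proved that it does so everywhere \cite{Oh}. The proof of Theorem \ref{th2} takes from \cite{Pa} the technique of reading a simplicial complex in a non-Hausdorff topology, and from \cite{Oh} that of identifying a point through the set of all limits of a sequence.

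The proofs are given in the last section. In each of them, we recognize topologically the one-edge free splittings and their adjacency relation. In $\bd$, the components of the manifold locus are open cells, and the one-edge splittings are the points which are intersections of closures of such cells. In $\UT$, they are the closed points which lie in the closure of an open point. The theorem of Aramayona and Souto \cite{AS} then provides an element of $\Out$.

Both descriptions, and the passage from splittings to arbitrary trees, require the one-edge splittings to be dense in $\Lambda$. Guirardel proved that their closure contains the simplicial trees of $\Lambda$ and the trees with dense orbits having at most $n-1$ ergodic measures, and he left the general case as a question \cite{Gu}. I know of no published proof, so a complete one is included in Section \ref{s:density}. We do not determine the homeomorphism group of $\Lambda$ itself.

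\section{Trees and free splittings}

We write $\ell_T$ for the translation length function of a tree $T$. For any $x\in T$,
\begin{equation}\label{length}
\ell_T(g)=\max\{0,\ d(x,g^2x)-d(x,gx)\}.
\end{equation}
If $T$ has trivial arc stabilizers and $g,g'$ are non-commuting hyperbolic elements, then
\begin{equation}\label{overlap}
\mathrm{length}\big(\mathrm{Axis}(g)\cap\mathrm{Axis}(g')\big)\leq \ell_T(g)+\ell_T(g'),
\end{equation}
since otherwise a nontrivial commutator would fix an arc.

Fix a basis of $F_n$, with word length $|\cdot|$, and set
\[
\|\ell\|=\sum_{g\in F_n}(2n)^{-|g|}\,|\ell(g)|.
\]
Length functions satisfy $\ell(g)\leq C|g|\max_{|b|\leq2}\ell(b)$ for a uniform constant $C$ (see \cite{CM}). For these functions, pointwise convergence is therefore equivalent to convergence in norm. For very small trees, it is also equivalent to convergence in the equivariant Gromov topology \cite{Pau}. We identify $\overline{CV}_n$ with the set of very small length functions of norm one. We say that a tree belongs to a subset of $\overline{CV}_n$ when its homothety class does.

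For a one-edge free splitting $e$, let $\ell_e$ be its length function when the edge has length one. Every free splitting has a unique expression $\sum x_e\ell_e$ with $x_e>0$. There is one term for each orbit of edges, vertices of valence two in the tree being ignored, and there are at most $3n-3$ terms. The free splittings thus form a simplicial complex $\FS$, whose closed simplices are affinely embedded in $\overline{CV}_n$. From now on, a \emph{vertex of $\FS$} is regarded as a point of $\bd$. It lies in $\Lambda$, since it has a vertex group of rank at least two. A splitting \emph{refines} the splittings in the faces of its simplex.

We shall use the following results.

\begin{theorem}[Aramayona--Souto \cite{AS}]\label{AS}
The complex $\FS$ is flag, and the natural map from $\Out$ to the automorphism group of its $1$-skeleton is an isomorphism.
\end{theorem}

\begin{theorem}[Guirardel \cite{Gu}]\label{Gu}
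Let $M\subset\Lambda$ be the closure of the set of vertices of $\FS$. Then $M$ contains every simplicial tree of $\Lambda$, and every nonempty closed invariant subset of $\overline{CV}_n$ contains $M$.
\end{theorem}

\begin{theorem}[Horbez {\cite[Theorem 3.6]{Ho}}]\label{Ho}
If a very small tree $T$ has trivial arc stabilizers, there are free minimal simplicial trees $S_k$ with $\ell_{S_k}\to\ell_T$ and with equivariant $1$-Lipschitz maps $S_k\to T$.
\end{theorem}

We also use Levitt's decomposition \cite{Le}. A very small tree is a finite graph of actions, whose edges have positive length and whose vertex trees have dense orbits. A vertex tree may be a point, which we can take to be a branch point. The other vertex trees have trivial arc stabilizers, and branch points are dense in each of their segments. A non-simplicial tree has such a vertex tree, and hence has hyperbolic elements of arbitrarily small translation length.

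The next lemma is the form in which we need Guirardel's theorem that $\OO$ is open.

\begin{lemma}\label{star}
Let $S\in\OO$. The free splittings which refine $S$ are obtained by replacing the vertices with trivial group by finite trees, and some of the tips by loops. They form finitely many open simplices, all contained in $\OO$, and their union is a neighborhood of $S$ in $\overline{CV}_n$.
\end{lemma}

\begin{proof}
A tip can only be replaced by a graph of groups of rank one with one attaching point. If this graph is not a point, it is a loop, and the resulting simplex is unique. This gives all but the last assertion.

Let $T_k\to S$. Choose equivariantly points $w_k\in T_k$ approximating the vertices $w$ of $S$ with trivial stabilizer. If $w$ is adjacent to a vertex $v$ with stabilizer $\langle a\rangle$, send $[w,v]$ to the shortest segment from $w_k$ to the fixed set or axis of $a$. If $a$ is hyperbolic in $T_k$, replace $v$ by a line, sent onto this axis. Send the other edges to geodesics. The lengths of the images of the edges of $S$ converge to their lengths in $S$, and their overlaps at the points $w_k$ tend to $0$. There is no overlap at the fixed set or axis of $a$, because $a$ and its nontrivial powers have the same fixed set in a very small tree. After folding the small overlaps, we obtain a locally isometric equivariant map from a refinement of $S$ to $T_k$. By minimality, it is an isometry onto $T_k$.
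\end{proof}

\section{Density of the one-edge splittings in $\Lambda$}\label{s:density}

\begin{proposition}\label{density}
We have $M=\Lambda$. In particular, every nonempty closed invariant subset of $\bd$ contains $\Lambda$, and $\Omega$ is dense in $\bd$.
\end{proposition}

By Theorem \ref{Gu}, we must show that $M$ contains all non-simplicial very small trees. In the next four lemmas we assume, in order to reach a contradiction, that some non-simplicial very small tree $T$ with trivial arc stabilizers is not in $M$. We shall find, at every small scale, a definite proportion of a fixed finite union of segments covered by long periodic stretches. There will not be enough room for all of them.

\begin{lemma}\label{ray}
There are cocompact simplicial trees $S_t$ $(t\geq0)$ and a tree $Y$, not necessarily minimal, and compatible equivariant surjections $S_s\to S_t\to Y$ $(s\leq t)$, with the following properties.
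\begin{enumerate}
\item These trees have trivial arc stabilizers, and every edge of $S_0$ is mapped isometrically into each of them.
\item For $x,y\in S_0$, the distance between their images in $S_t$ decreases to the distance between their images in $Y$.
\item The path $\ell_t=\ell_{S_t}$ is continuous, and on each bounded interval it meets finitely many simplices of $\FS$.
\item The minimal subtree of $Y$ is not simplicial and is not in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{Ho}, choose a simplicial tree $S_0$ with a $1$-Lipschitz map to $T$, so close to $T$ that no length function between $\ell_T$ and $\ell_{S_0}$ is in $M$. After straightening the map and shortening or collapsing edges, we may assume that it is isometric on edges.

Consider the cocompact simplicial trees through which $S_0\to T$ factors by equivariant $1$-Lipschitz surjections. Their arc stabilizers are trivial. Given $S_k$, choose such a tree $S_{k+1}$ between $S_k$ and $T$, whose quotient has volume within $1/(k+1)$ of the infimum. After subdivision, $S_k\to S_{k+1}$ is a finite composition of folds \cite{BF1}. Performing the folds continuously defines $S_t$. Let $Y$ be the quotient of $S_0$ by the limit pseudometric. It maps to $T$, and each of its segments is covered by finitely many images of edges of $S_0$. This gives (1)--(3), and $\ell_T\leq\ell_Y\leq\ell_{S_0}$.

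Suppose that the minimal subtree of $Y$ is simplicial. Each component of its complement has trivial stabilizer, and the image of an edge of $S_0$ meets at most two components. So these components are finite trees, in finitely many orbits, and $Y$ is simplicial and cocompact. As $T$ is not simplicial, the map $Y\to T$ identifies two germs of edges at some vertex. They lie in different orbits, because arc stabilizers of $T$ are trivial. Folding them slightly gives a tree $Y'$ such that, for all $k$,
\[
\mathrm{vol}(Y'/F_n)<\mathrm{vol}(Y/F_n)\leq \mathrm{vol}(S_{k+1}/F_n)\leq \mathrm{vol}(Y'/F_n)+\tfrac1{k+1}.
\]
This is impossible.
\end{proof}

Rescale so that $\|\ell_Y\|=1$. Let $X$ be the disjoint union of one edge from each orbit of edges of $S_0$, with its Lebesgue measure $m$. We identify measurable functions on $X$ with invariant measurable functions on $S_0$.

Write $\ell_t=\sum x_e(t)\ell_e$, where $e$ runs over the orbits of edges of the minimal subtree of $S_t$. We call $\|\ell_e\|$ the \emph{size} of $e$, and $x_e(t)\|\ell_e\|$ its \emph{mass}. The \emph{$e$-length} of a segment of $S_t$ is the length of its intersection with the orbit $e$.

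Every sequence $t_k\to\infty$ has a subsequence along which the orbits of edges can be labelled $e^1_k,\dots,e^r_k$ so that the following hold. The length $x^i_k$ of $e^i_k$ converges, and the indicator function $\chi^i_k$ of its preimage in $X$ converges weak-$*$ in $L^\infty(X)$ to a function $\varphi^i$. We call such a sequence \emph{good}, and we say that the index $i$ is \emph{short} if $x^i_k\to0$. The following lemma is a variant of the relation between edges and ergodic measures used in \cite{Gu}.

\begin{lemma}\label{pure}
For a good sequence, the following hold.
\begin{enumerate}
\item The functions $x^i_k\ell_{e^i_k}$ converge to a function $\ell^i$. If $\varphi^i=\lambda\varphi^j$, then $\ell^i=\lambda\ell^j$. Moreover $\|\ell^i\|\leq p\int_X\varphi^i$, where $p$ depends only on $S_0$.
\item If $i$ and $j$ are short, then either $\varphi^i$ and $\varphi^j$ are proportional, or $\varphi^i\varphi^j=0$ almost everywhere.
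\end{enumerate}
\end{lemma}

\begin{proof}
Take two segments, each contained in an edge of $S_0$, with the same image in $Y$. Their images in $S_{t_k}$ are geodesics whose corresponding endpoints are at distance $o(1)$. Hence the integrals of $\chi^i_k$ over the two segments differ by $o(1)$. It follows that $\varphi^i$ descends to an invariant function on $Y$, defined almost everywhere on each segment.

Let $x,y\in S_0$. Cut the segment joining their images in $Y$ into finitely many pieces which lift to edges of $S_0$. The gaps between consecutive lifts have length $o(1)$ in $S_{t_k}$. So the $e^i_k$-length of the segment joining the images of $x$ and $y$ in $S_{t_k}$ converges to the integral of $\varphi^i$ over the segment in $Y$. Statement (1) follows from this and from \eqref{length}, since $[x,gx]\subset S_0$ has $O(|g|)$ edges.

Suppose that $i$ is short. Let $\alpha$ be the indicator function of a set $\{\varphi^j>s\}\subset Y$, pulled back to $S_{t_k}$ and to $X$. By invariance, it has the same mean $a_k$ on all edges in the orbit $e^i_k$. The image of an interval $J\subset X$ meets this orbit in whole edges and at most two partial ones, so
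\[
\int_J\alpha\chi^i_k=a_k\int_J\chi^i_k+O(x^i_k).
\]
If $a$ is a limit point of $(a_k)$, we get $\alpha\varphi^i=a\varphi^i$ almost everywhere. Since $s$ and $j$ are arbitrary, every $\varphi^j$, including $\varphi^i$, is almost everywhere constant on $\{\varphi^i>0\}$. Exchanging $i$ and $j$ gives (2).
\end{proof}

Fix one good sequence. If $\ell^i$ vanished for all short $i$, the positive values of $\ell_Y=\sum\ell^i$ would be bounded away from zero, contrary to Lemma \ref{ray}(4). So some short index has limit mass $\delta_0>0$, and the sizes of the corresponding edges tend to infinity.

Let $\rho>0$ be the distance from $\ell_Y$ to the cone over $M$. By Theorem \ref{Gu},
\begin{equation}\label{inO}
\text{every free splitting at distance less than $\rho$ from $\ell_Y$ belongs to $\OO$.}
\end{equation}
Fix $0<\delta<\min\{\delta_0,\rho/3n\}$, and call an edge \emph{heavy} at time $t$ if its mass is at least $\delta$. Let $\ell^h_t$ be the sum of the heavy terms of $\ell_t$. Choose $t_0$ so that for $t\geq t_0$ we have $\|\ell_t\|\leq2$ and
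\[
\|\ell^h_t-\ell_Y\|\leq(3n-2)\delta<\rho .
\]
Let $a(t)$ be the largest size of a heavy edge. This function is unbounded because $\delta<\delta_0$, and it is bounded on bounded intervals.

\begin{lemma}\label{scale}
For every $N>a(t_0)$ there is a time $t(N)>t_0$ with $N\leq a(t(N))\leq 3nN$.
\end{lemma}

\begin{proof}
By Lemma \ref{ray}(3), there is a first time $t>t_0$ at which $a(t)\geq N$. Suppose that an edge $e$ of size greater than $3nN$ is heavy at time $t$. For $s<t$ close to $t$, it is an edge of $S_s$, and it is not heavy since $a(s)<N$.

The splitting $\ell_s$ refines $\ell^h_s$, which is in $\OO$. If $e$ came from a vertex of $\ell^h_s$ with trivial group, an axis would cross $e$ at most once between two consecutive heavy edges. This would give $\|\ell_e\|\leq(3n-3)a(s)<3nN$. So, by Lemma \ref{star}, $e$ is a loop replacing a tip. If $\gamma$ generates the group of that tip, then $\ell_e(\gamma)=1$ and
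\[
x_e(t)\leq\ell_t(\gamma)\leq\ell_s(\gamma)=x_e(s).
\]
Thus $e$ is heavy at time $s$, a contradiction.
\end{proof}

\begin{lemma}\label{periodic}
There are constants $c,C>0$ with the following property. Every sequence $N_k\to\infty$ has a subsequence along which there are primitive elements $\gamma_k\in F_n$ and sets $P_k\subset X$ such that
\begin{enumerate}
\item $c\leq N_k\,\ell_Y(\gamma_k)\leq C$ and $m(P_k)\geq c$;
\item $P_k$ is a disjoint union of $o(N_k)$ intervals, each of which is mapped into the axis in $Y$ of a conjugate of $\gamma_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The times $t_k=t(N_k)$ tend to infinity. We may assume that they form a good sequence, that the set of heavy indices is constant, and that $e_k=e^1_k$ is a heavy edge of largest size. Every heavy edge has length at least $\delta/(3nN_k)$, and
\begin{equation}\label{xk}
\frac{\delta}{3nN_k}\leq x^1_k\leq\frac2{N_k},\qquad \int_X\varphi^1\geq\frac\delta p .
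\end{equation}

Let $H_1$ be the set of short heavy indices $i$ for which $\varphi^i$ is proportional to $\varphi^1$, and let $H_2$ be the set of the other heavy indices. Write $\sum_{i\in H_1}\varphi^i=\lambda\varphi^1$. Let $S'_k$ be the free splitting with length function
\[
\lambda x^1_k\ell_{e_k}+\sum_{i\in H_2}x^i_k\ell_{e^i_k}.
\]
By Lemma \ref{pure}(1), it has the same limit as $\ell^h_{t_k}$. By \eqref{inO}, $S'_k\in\OO$ for large $k$.

Given $\eta>0$, choose a finite union of intervals $U\subset X$ which differs from $\{\varphi^1>0\}$ by a set of measure less than $\eta$. Let $i\in H_2$. If $i$ is not short, the image of $U$ in $S_{t_k}$ meets the orbit $e^i_k$ a bounded number of times. If $i$ is short, then $\int_U\varphi^i\leq\eta$ by Lemma \ref{pure}(2), and this number is at most $(\eta+o(1))\,3nN_k/\delta$. Remove from $U$ the preimages of all these edges, and let $\eta$ tend to $0$ slowly with $k$. We obtain $o(N_k)$ disjoint intervals of $X$ whose images avoid the edges indexed by $H_2$ and have total $e_k$-length at least $\delta/p-o(1)$.

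Discard the intervals which cross fewer than three whole $e_k$-edges. Trim each of the others so that it runs from the origin of its first whole $e_k$-edge to the origin of its last one. By \eqref{xk}, the loss of $e_k$-length is $o(1)$. Let $P_k$ be the union of the trimmed intervals.

In particular, the tree $S'_k$ contains a geodesic made of three consecutive $e_k$-edges. Suppose that $e_k$ is not a loop in the quotient of $S'_k$. Since $S'_k\in\OO$, both its ends must then be tips, which forces $n=2$. So $e_k$ is a loop, and its vertex has trivial group. Let $\gamma_k$ be the primitive element defined by this loop.

The successive $e_k$-edges crossed by one of our intervals have the form $\varepsilon,g\varepsilon,g^2\varepsilon,\dots$, with coherent orientations, where $g$ is conjugate to $\gamma_k^{\pm1}$. The trimmed interval is therefore mapped to a geodesic of $S_{t_k}$ passing successively through points $y,gy,\dots,g^jy$, where $j\geq2$ is its number of $e_k$-edges. It is also mapped isometrically to $Y$. By \eqref{length}, its image in $Y$ lies on the axis of $g$ and has length $j\,\ell_Y(\gamma_k)$, and $\ell_Y(\gamma_k)\geq x^1_k$.

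Let $J_k$ be the sum of the integers $j$ over all intervals. For large $k$,
\[
\frac{\delta}{2p}\leq J_kx^1_k\leq J_k\,\ell_Y(\gamma_k)=m(P_k)\leq m(X).
\]
Hence $x^1_k\leq\ell_Y(\gamma_k)\leq 2p\,m(X)\,x^1_k/\delta$, and \eqref{xk} gives (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
We first finish the case of trivial arc stabilizers. Choose $D>C/c$ and an integer $q>m(X)/c$. Apply Lemma \ref{periodic} to the sequences $N_k=kD^j$ for $j=1,\dots,q$, passing to a common subsequence. We get elements $\gamma^j_k$ and sets $P^j_k$.

For $i\neq j$, the primitive elements $\gamma^i_k$ and $\gamma^j_k$ have different translation lengths in $Y$, so no conjugate of one commutes with a conjugate of the other. By \eqref{overlap}, an interval of $P^i_k$ and an interval of $P^j_k$ overlap in length $O(1/k)$. The number of overlapping pairs is at most the total number of intervals, which is $o(k)$. Hence $m(P^i_k\cap P^j_k)\to0$, and $qc\leq m(X)$. This contradiction shows that $M$ contains every non-simplicial very small tree with trivial arc stabilizers.

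For the general case we use Dehn twists, in the manner of Cohen and Lustig \cite{CL}. Let $T$ be any non-simplicial very small tree. Let $T'$ be obtained by collapsing the edges with nontrivial stabilizer in Levitt's decomposition. By the first case, $T'\in M$. Also $M$ contains a tree with free action, for instance the attracting tree of an atoroidal fully irreducible automorphism. Its orbit is dense in $M$ by Theorem \ref{Gu}. So there are trees $T_k\in M$ with free action such that $\ell_{T_k}\to\ell_{T'}$.

The fixed set in $T$ of a nontrivial arc stabilizer is an interval $Z$, which is a union of collapsed edges. Two such intervals share at most one point. The setwise stabilizer of $Z$ is the maximal cyclic group which fixes it. We can therefore choose equivariantly a generator $c_Z$ of this group and an isometric coordinate $u_Z:Z\to\mathbb R$. We have $0<\ell_{T_k}(c_Z)\to0$. Put $\nu_{k,Z}(z)=\lfloor u_Z(z)/\ell_{T_k}(c_Z)\rfloor$. If $[x,y]\subset T$ crosses $Z_1,\dots,Z_r$ in this order, along nondegenerate segments $[p_i,q_i]$, set
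\[
w_k(x,y)=c_{Z_1}^{\,n_1}\cdots c_{Z_r}^{\,n_r},\qquad n_i=\nu_{k,Z_i}(q_i)-\nu_{k,Z_i}(p_i).
\]
Then $w_k(x,y)w_k(y,z)=w_k(x,z)$ and $w_k(gx,gy)=gw_k(x,y)g^{-1}$. Fix $x$ in a vertex tree. The formula $\tau_k(g)=w_k(x,gx)\,g$ defines an automorphism of $F_n$, namely a product of Dehn twists along the collapsed edges.

Fix $g$ and use the above notation for $[x,gx]$. Let $x_k\in T_k$ approximate the image of $x$ in $T'$. Let $y_i\in T_k$ be a point of the axis of $c_{Z_i}$ approximating the image of $Z_i$, and put $v_i=c_{Z_1}^{\,n_1}\cdots c_{Z_i}^{\,n_i}$. Consider the broken geodesic of $T_k$ through
\[
x_k,\ y_1,\ v_1y_1,\ v_1y_2,\ v_2y_2,\ \dots,\ v_ry_r,\ v_rgx_k=\tau_k(g)x_k.
\]
The lengths of its pieces converge to those of the pieces into which the points $p_i,q_i$ cut $[x,gx]$. Ignore the pieces whose length tends to $0$. Two consecutive remaining pieces overlap in length $o(1)$. When both lie on axes, this follows from \eqref{overlap}. Otherwise it holds because $c_{Z_i}$ fixes no arc of $T'$. Hence $d(x_k,\tau_k(g)x_k)\to d(x,gx)$. By \eqref{length}, $\ell_{T_k}\circ\tau_k\to\ell_T$, so $T\in M$.

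Thus $M=\Lambda$. The remaining assertions follow from Theorem \ref{Gu}.
\end{proof}

\section{Cells in $\bd$}

A homeomorphism of $\bd$ need not preserve the simplices of $\Omega$, because $\Omega$ is a manifold along some of their common faces. We therefore group the simplices into larger cells.

We identify an open simplex of $CV_n$ with its marked graph $G$, and the edges of $G$ with vertices of $\FS$. A loop of $G$ is \emph{terminal} if it consists of one edge and its vertex has valence three.

\begin{definition}[Cell]
Let $G$ be a marked graph whose set $L$ of terminal loops is nonempty, and let $R$ be the set of its other edges. The \emph{cell} $c(G)$ is the set of points $\sum x_e\ell_e$ of the closed simplex of $G$ such that $x_e>0$ for all $e\in R$ and $x_e=0$ for at least one $e\in L$. It is a \emph{top cell} if $G$ is trivalent.
\end{definition}

A point of $\Omega$ determines a marked graph, obtained by replacing all its tips by loops. So the cells form a partition of $\Omega$, which is locally finite by Lemma \ref{star}.

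Let $\Delta^L$ and $\Delta^R$ be the closed simplices spanned by $L$ and $R$. The closure $\bar c(G)$ is the join $\partial\Delta^L*\Delta^R$. It is the affine cone, with apex the barycenter of $\Delta^R$, over the sphere
\[
\bar c(G)\setminus c(G)=\partial\Delta^L*\partial\Delta^R.
\]
Thus $c(G)$ is an open ball of dimension $|L|+|R|-2$. This dimension is $3n-5$ exactly for top cells.

Suppose that $\bar c(G)$ meets $c(G')$. By Lemma \ref{star}, $G$ refines $G'$. Conversely, if $G$ refines $G'$, the terminal loops of $G'$ are terminal in $G$, so $c(G')\subset\bar c(G)$. In particular, the boundary sphere of a cell is a union of cells of smaller dimension and of points of $\Lambda$.

We also note the following fact.
\begin{equation}\label{face}
\text{Every free splitting in $\bd$ lies in the closure of a $(3n-5)$-simplex of $\Omega$.}
\end{equation}
Indeed, replace each vertex whose group has rank $r\geq1$, unless it is a tip, by a vertex with trivial group joined to $r$ new tips. Then replace all tips but one by loops, and make the other vertices trivalent.

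\begin{proposition}\label{manifold}
The top cells are the connected components of the set $\mathcal R$ of points of $\bd$ which have an open neighborhood homeomorphic to $\mathbb R^{3n-5}$.
\end{proposition}

\begin{proof}
By Lemma \ref{star}, top cells are open in $\bd$. So they lie in $\mathcal R$, and it suffices to show that $\mathcal R$ contains nothing else.

Consider a splitting in $\Omega$ with one tip, one vertex of valence four, and all other vertices trivalent. By Lemma \ref{star}, it has a neighborhood in $\bd$ made of three $(3n-5)$-simplices glued along a common face of codimension one. By invariance of domain, it is not in $\mathcal R$. The closed set $\bd\setminus\mathcal R$ therefore contains the closures of the simplices of such splittings, and these cover all cells which are not top cells. Being nonempty and invariant, it also contains $\Lambda$, by Proposition \ref{density}.
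\end{proof}

\begin{proposition}\label{recognize}
\leavevmode
\begin{enumerate}
\item Two distinct vertices of $\FS$ are adjacent if and only if some closed top cell contains both.
\item A point of $\bd$ is a vertex of $\FS$ if and only if it is the intersection of finitely many closed top cells.
\item A closed top cell is determined by the vertices of $\FS$ it contains.
\item Two points of $\Omega$ are in the same cell if and only if they lie in the same closed top cells.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) A closed cell is a union of faces of one simplex. Conversely, a splitting with two edges lies in $\bd$ since $n\geq3$, and \eqref{face} applies.

(2) An intersection of closed cells is a subcomplex of $\FS$, so if it is a point, it is a vertex. Conversely, let $v$ be a vertex. By \eqref{face}, it lies in a closed top cell $\bar c(G)$. For each edge $w\neq v$ of $G$, we must find a closed top cell containing $v$ but not $w$.

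Suppose that $w$ is not a loop of $G$. A Whitehead move on $w$ produces a vertex $u\neq w$ of $\FS$ which is adjacent to $v$ and not to $w$. By (1), there is a closed top cell containing $u$ and $v$, and it does not contain $w$.

Suppose that $w$ is a loop, and let $s$ be the other edge at its vertex. If $s\neq v$, a Whitehead move on $s$ gives a trivalent graph containing $v$ and $w$ in which $w$ is not a loop, and the previous argument applies. If $s=v$, the part of $G$ on the other side of $v$ has rank $n-1\geq2$. Replace it by a trivalent graph without loops, attaching $v$ to the middle of an edge. The only terminal loop of the new marked graph is $w$. Its closed cell is the face opposite to $w$, which contains $v$.

(3) If $G$ has at least two terminal loops, $\bar c(G)$ contains all $3n-3$ vertices of the simplex of $G$. Otherwise it is the simplex spanned by its $3n-4$ vertices.

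(4) The closed top cells containing a point of $c(G)$ correspond to the trivalent refinements of $G$. These determine $G$: an edge belongs to all of them only if it is an edge of $G$, since each new edge can be removed by a Whitehead move.
\end{proof}

\section{Closures of points in $\UT$}

\begin{definition}[Collapse]
A tree $T'$ is a \emph{collapse} of $T$ if there is an equivariant surjection $f:T\to T'$ which sends each segment $[x,y]$ continuously and monotonically onto $[f(x),f(y)]$. For $T\in\bd$, we denote by $D(T)$ the set of points of $\bd$ which are collapses of $T$.
\end{definition}

The set $D(T)$ contains $T$ and is a union of equivalence classes. The equivalence class of a free splitting is its open simplex.

\begin{lemma}\label{collapse}
Let $T,T'\in\bd$.
\begin{enumerate}
\item The set $D(T)$ is closed.
\item If $T'\in D(T)$ and $T\in D(T')$, then $T$ and $T'$ are equivalent.
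\end{enumerate}
\end{lemma}

\begin{proof}
(1) A \emph{length measure} on $T$ is an invariant family of finite non-atomic Borel measures on the segments of $T$, compatible with restriction. A collapse $f$ defines one, by $\mu([x,y])=d(f(x),f(y))$. Conversely, a length measure $\mu$ defines a pseudometric on $T$, whose quotient is a minimal tree and a collapse of $T$. Its length function is $\ell_\mu(g)=\mu([x,gx])$, with $x$ in the fixed set or axis of $g$. This is linear in $\mu$.

A very small tree with dense orbits has finitely many ergodic length measures up to scaling, and every length measure on it is a nonnegative combination of them \cite[Corollary 5.4]{Gu}. Apply this to the minimal subtrees of the nondegenerate vertex trees in Levitt's decomposition. These subtrees contain the interiors of all segments of the vertex trees. We conclude that the functions $\ell_\mu$ form a finitely generated cone. There is one generator for each orbit of edges, and one for each of these ergodic measures which is finite on all segments of $T$. Such a cone is closed, and $D(T)$ is its intersection with $\bd$.

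(2) Let $f:T\to T'$ and $f':T'\to T$ be collapses, and let $F=f'\circ f$. The map $F$ sends each axis monotonically onto itself and preserves its ends. It also sends the center of three points to the center of their images. By minimality, each branch point is the center of three ends of axes, so it is fixed by $F$. By continuity on segments, $F$ fixes all vertex trees pointwise. Hence $f$ is injective on their union. After being made affine on each edge, $f$ is strictly monotone on every segment, and it is an equivalence.
\end{proof}

\section{Proofs of Theorems \ref{th1}, \ref{th2} and \ref{th3}}

\begin{proof}[Proof of Theorem \ref{th1}(1)]
By Proposition \ref{manifold}, $h$ permutes the top cells, and hence their closures. By Proposition \ref{recognize}(1) and (2), it induces an automorphism of the $1$-skeleton of $\FS$. By Theorem \ref{AS}, there is a unique $\Phi\in\Out$ which agrees with $h$ on the vertices. The vertices are dense in $\Lambda$ by Proposition \ref{density}, so $h=\Phi$ on $\Lambda$.
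\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}(2)]
By Proposition \ref{recognize}(3) and (4), each element of $K$ preserves every cell.

Let $h_k$ converge to the identity, and let $\Phi_k$ be the corresponding elements of $\Out$. Fix a top cell $c$. Since $c$ is open, $\Phi_k(c)=h_k(c)=c$ for large $k$, so $\Phi_k$ lies in the finite stabilizer of a marked graph. Moreover $\Phi_k(v)\to v$ for each vertex $v$. Hence $\Phi_k=1$ for large $k$, and $K$ is open.

Let $K_i$ be the subgroup of $K$ which fixes pointwise all cells of dimension less than $i$. Then $K_0=K$, and $K_{3n-4}$ is trivial. It suffices to deformation retract $K_i$ onto $K_{i+1}$. We use Alexander's trick, taking care of continuity along $\Lambda$. The \emph{displacement} of a map $f$ on a set is the supremum of $\|f(y)-y\|$ on that set.

Consider a family $f=(f_c)$ of homeomorphisms of the closed $i$-cells, each equal to the identity on the boundary sphere. Call it \emph{null} if, for every $\varepsilon>0$, only finitely many $f_c$ have displacement greater than $\varepsilon$. Extend a null family by the identity on $\Lambda$ and on the cells of smaller dimension. Then extend it to the cells of larger dimension by successive coning. This gives a bijection $E(f)$ of $\bd$.

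Affine coning does not increase displacements, and each cell lies in the closure of finitely many cells. So, for every $\varepsilon>0$, the displacement of $E(f)$ exceeds $\varepsilon$ on only finitely many cells. It follows that $E(f)$ is continuous at the points of $\Lambda$. It is continuous on $\Omega$ by local finiteness, so $E(f)\in K_i$. Coning does not increase uniform distances either, so $E$ is continuous for the uniform metrics. This construction also shows that every point of $\Omega$ is moved by some element of $K$.

Let $h\in K_i$. The set $\{y:\|h(y)-y\|\geq\varepsilon\}$ is a compact subset of $\Omega$, so it meets finitely many cells. The restrictions of $h$ to the closed $i$-cells therefore form a null family. For an $i$-cell $c$ with apex $b$ and for $s\in[0,1]$, define
\[
f^s_c\big(b+s(y-b)\big)=b+s\big(h(y)-b\big)\qquad(y\in\bar c),
\]
and let $f^s_c$ be the identity on the rest of $\bar c$. Its displacement is at most that of $h$ on $c$. Hence $f^s$ is a null family, and it depends continuously on $(s,h)$ in the uniform metric. The homeomorphism
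\[
E(f^s)\circ E(f^1)^{-1}\circ h
\]
is equal to $h$ for $s=1$, and it lies in $K_{i+1}$ for $s=0$. If $h\in K_{i+1}$, it is equal to $h$ for all $s$. This is the required deformation retraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
An open point of $\UT$ is an equivalence class which is open in $\bd$. Such a class meets $\Omega$, which is dense by Proposition \ref{density}. By Lemma \ref{star} and \eqref{face}, the open points are therefore exactly the $(3n-5)$-simplices of $\Omega$. The closure of such a point is the set of faces of the simplex.

By \eqref{face}, the vertices of $\FS$ are the closed points which lie in the closure of an open point. Two of them are adjacent exactly when they lie in the closure of the same open point. So a homeomorphism $h$ of $\UT$ induces an automorphism of the $1$-skeleton of $\FS$. By Theorem \ref{AS}, it remains to show that $h$ is the identity if it fixes every vertex.

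Assume that it does. Then $h$ permutes the classes of free splittings, which are the points in the closures of open points. It fixes each of them, since such a class is determined by the vertices in its closure.

Let $T\in\bd$ not be a free splitting, and write $h[T]=[T']$. Then $T'$ is not a free splitting either. By Proposition \ref{density}, there are vertices $v_k\to T$. By Lemma \ref{collapse}(1), the set $D(T)\cup\{v_k:k\geq1\}$ is closed. It is a union of equivalence classes, so its image in $\UT$ is closed. The sequence $[v_k]=h[v_k]$ converges to $[T']$, and hence $T'\in D(T)$. The same argument applied to $h^{-1}$ gives $T\in D(T')$. By Lemma \ref{collapse}(2), $[T']=[T]$.
\end{proof}

For the last theorem we need three more known results. Let $\mathcal F$ be the free factor graph, and let $\pi:CV_n\to\mathcal F$ be the usual coarsely equivariant projection, taken constant on open simplices.

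\begin{enumerate}
\item[(a)] The complex $\FS$ is exhausted by finite subcomplexes $A$ such that every injective simplicial map $A\to\FS$ is the restriction of an automorphism (Bering--Leininger \cite{BL}).
\item[(b)] The graph $\mathcal F$ is hyperbolic. Any two points of $CV_n$ are joined by a path, through finitely many simplices, whose projection stays within a uniform distance of a geodesic (Bestvina--Feighn \cite{BF3}).
\item[(c)] For each uniquely ergodic arational tree $T$ there is a point $\xi\in\partial\mathcal F$ such that a sequence $S_k\in CV_n$ converges to $T$ if and only if $\pi(S_k)\to\xi$ (Bestvina--Reynolds \cite{BR}, Hamenst\"adt \cite{Ha}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $c$ be a top cell with $\bar c\subset U$. Then $h(c)$ is a connected open subset of $\mathcal R$. Its closure is $h(\bar c)$, so its frontier is disjoint from $\mathcal R$. By Proposition \ref{manifold}, $h(\bar c)$ is a closed top cell.

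Choose one representative in each of the finitely many orbits of open simplices of $CV_n$. For each open simplex $\sigma$, choose $\psi_\sigma\in\Out$ carrying its representative to $\sigma$. Call $\sigma$ and $\sigma'$ \emph{incident} if they are equal or one is a face of the other. For incident simplices, the elements $\psi_\sigma^{-1}\psi_{\sigma'}$ form a finite set $\Sigma$.

Choose a finite set $A_0$ of vertices of $\FS$ with trivial pointwise stabilizer. Choose $A$ as in (a), containing $\Sigma A_0$ and the vertices of the representative simplices. By Proposition \ref{recognize}, there is a finite family of closed top cells such that each edge of $A$ lies in one of them and each vertex of $A$ is the intersection of some of them. Let $B$ be their union.

Suppose that $\psi_\sigma B\subset U$. By the first paragraph and Proposition \ref{recognize}, $h$ sends the vertices of $\psi_\sigma A$ to vertices and preserves their adjacency. By (a) and Theorem \ref{AS}, it agrees on these vertices with a unique $\Phi_\sigma\in\Out$. If $\sigma$ and $\sigma'$ are incident and $\Phi_\sigma,\Phi_{\sigma'}$ are both defined, they agree on $\psi_{\sigma'}A_0$, so they are equal.

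Let $T\in U$ be uniquely ergodic and arational. Let $\sigma_k$ be open simplices of $CV_n$ whose closures contain points converging to $T$. By (c), $\pi(\sigma_k)\to\xi$. By (b), we can insert simplices into this sequence so that consecutive ones are incident and the projections still converge to $\xi$. The set $B$ lies in the closure of finitely many open simplices of $CV_n$. So (c) shows that the sets $\psi_{\sigma_k}B$ converge to $T$. Hence $\Phi_{\sigma_k}$ is eventually defined and equal to a fixed element $\Phi$. Interleaving two sequences shows that $\Phi$ depends only on $T$.

It follows that $h(v)=\Phi(v)$ for all vertices $v$ of $\FS$ in some open neighborhood $U'\subset U$ of $T$. By Proposition \ref{density}, $h=\Phi$ on $U'\cap\Lambda$.
\end{proof}

\end{document}
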